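\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Sph}{\mathbb{S}^{2}}
\newcommand{\SO}{\mathrm{SO}_{3}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\NS}{\langle S\rangle}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title[Pair correlation on individual spheres]{Pair correlation of lattice points on individual spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11E25, 11F60, 11K36}
\begin{abstract}
We prove that the integer solutions of $x_1^2+x_2^2+x_3^2=n$ have Poisson pair correlation, at the mean spacing and at all larger scales, as the number of primes whose square divides $n$ tends to infinity. This is the asymptotic formula which Bourgain, Rudnick and Sarnak conjectured for squarefree $n$. It applies in particular to the rational points of almost every odd height on the two-sphere. Under the same condition we determine the number variance in small caps.
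\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $n$ be a positive integer, let
\[
\Ecal(n)=\{x\in\Z^3:|x|^2=n\},
\]
and let $\Ecal^*(n)$ be the subset of primitive vectors. By the theorem of Legendre and Gauss, $\Ecal^*(n)$ is non-empty exactly when $n\not\equiv0,4,7\bmod 8$, and we call such $n$ \emph{admissible}. Duke \cite{Duke} and Golubeva and Fomenko \cite{GF} proved that the directions $\hat x=x/|x|$ of these vectors equidistribute on the unit sphere $\Sph$ with respect to the normalized area $\vol$. One may then ask whether they also resemble independent random points at small distances.

The basic statistic for this question is the pair correlation, or Ripley's function. Let $\Ecal$ be either $\Ecal(n)$ or $\Ecal^*(n)$, let $N=|\Ecal|$, and put
\[
K_r(\Ecal)=\big|\{(x,y)\in\Ecal^2:0<|\hat x-\hat y|<r\}\big|.
\]
A cap of Euclidean radius $r$ has area $r^2/4$, so the random model predicts
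\begin{equation}\label{eq:conj}
K_r(\Ecal)\sim\frac{N^2r^2}{4}.
\end{equation}
Bourgain, Rudnick and Sarnak \cite{BSR,BRS} conjectured \eqref{eq:conj} for squarefree $n$ and $N^{-1+\varepsilon}\le r\le2$. They proved an upper bound of this order in the absence of Landau--Siegel zeros, and they announced \eqref{eq:conj} at the very smallest scales for almost all $n$. They point out that they have no lower bound for individual $n$. The scale of most interest is the mean spacing $r\asymp N^{-1/2}$, and to our knowledge no explicit sequence of spheres was known to satisfy \eqref{eq:conj} there. Our first result provides such sequences.

\begin{thm}\label{thm:pair}
There are absolute constants $c,\omega_0>0$ with the following property. Let $n$ be admissible, let $\omega$ be the number of primes $p$ with $p^2\mid n$, and assume $\omega\ge\omega_0$. Let $\Ecal$ be $\Ecal(n)$ or $\Ecal^*(n)$. Then for $e^{-c\omega}N^{-1/2}\le r\le2$ we have
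\[
K_r(\Ecal)=\frac{N^2r^2}{4}\big(1+O(e^{-c\omega})\big),
\]
with an absolute implicit constant.
\end{thm}

Nothing is assumed about the sizes of the $\omega$ primes or about the squarefree part of $n$. For odd $q$, the directions of $\Ecal^*(q^2)$ are the rational points of height $q$ on $\Sph$, and almost every $q$ has at least $\frac12\log\log q$ distinct prime factors. Hence we obtain the following
\begin{cor}\label{cor:main}
\begin{enumerate}
\item For all odd $q$ outside a set of density zero, the rational points of height $q$ satisfy \eqref{eq:conj} with relative error $O((\log q)^{-c/2})$, uniformly for $(\log q)^{-c/2}N^{-1/2}\le r\le2$.
\item For every $\varepsilon>0$ there is an odd integer $Q$ such that every admissible multiple $n$ of $Q$ satisfies \eqref{eq:conj} with relative error at most $\varepsilon$, uniformly for $\varepsilon N^{-1/2}\le r\le2$.
\end{enumerate}
\end{cor}

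We deduce Theorem~\ref{thm:pair} from an asymptotic formula for the number variance. Equip $G=\SO(\R)$ with its Haar probability measure, and for real-valued $\phi\in L^2(\Sph)$ let
\[
\Var(\Ecal,\phi)=\int_G\Big(\sum_{x\in\Ecal}\phi(g^{-1}\hat x)-N\int_{\Sph}\phi\Big)^2\,\mathrm{d}g.
\]
\begin{thm}\label{thm:var}
There are absolute constants $c,\omega_0>0$ such that the following holds for $n$, $\omega$ and $\Ecal$ as in Theorem~\ref{thm:pair}. If $\phi$ is supported in a cap of area at most $\omega^{c\omega}/N$, then
\[
\Var(\Ecal,\phi)=N\|\phi\|_2^2\big(1+O(e^{-c\omega})\big),
\]
with an absolute implicit constant.
\end{thm}

This formula is conjectured in \cite{BRS} for caps and annuli of area between $N^{-1+\varepsilon}$ and $N^{-\varepsilon}$. If $n=q^2$ and $q$ is the product of the first $\omega$ odd primes, then $\omega^\omega=N^{1+o(1)}$, so Theorem~\ref{thm:var} covers caps of area up to $N^{-1+c+o(1)}$.

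For squarefree $n$, the variance was bounded up to a factor $n^\varepsilon$ in \cite{BRS} under the Lindel\"of Hypothesis, and up to a constant by Shubin \cite{Shubin} under the Grand Riemann Hypothesis. Humphries and Radziwi{\l}{\l} \cite{HumRad} obtained the asymptotic formula for sufficiently thin annuli, and Lutsko \cite{Lutsko} proved upper bounds on average over $n$. Closest to our setting is the work of Burrin and Gr\"obner \cite{BG}, who use Hecke operators and Deligne's theorem to bound the variance of $\Ecal^*(q^2)$ in caps up to a factor $q^\varepsilon$. Such an upper bound gives \eqref{eq:conj} for $r\ge N^{-1/2+\varepsilon}$. At the mean spacing one needs the exact constant in the variance.

The square factors are essential to our argument. The conjecture for squarefree $n$ remains open, as do the case of prime height and the scales far below the mean spacing.

We use two deep results, both stated in Section~\ref{sec:hecke}. One is Deligne's theorem. The other is the recent exclusion of Landau--Siegel zeros by OpenAI \cite{OpenAI}, for which Kerr \cite{Kerr} gave a simpler proof. The latter enters only in Lemma~\ref{lem:euler}. It is not needed when the squarefree part of $n$ is bounded, as in the first part of Corollary~\ref{cor:main}.

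\subsection*{A sketch of the proof of Theorem~\ref{thm:var}}
Write $n=dq^2$ with $d$ squarefree, and suppose for simplicity that $q$ is a product of distinct large primes and that $\phi$ lives at the mean spacing. Then $\Ecal(n)$ is essentially the image of $\Ecal(d)$ under the Hecke correspondence of degree $q$. So there is a measure $\sigma$ on the normalized Hecke eigenvalues $\tau_p\in[-2,2]$ such that
\[
\frac{\Var(\Ecal(n),\phi)}{N\|\phi\|_2^2}\approx\int\prod_{p\mid q}\tau_p^2\,\mathrm{d}\sigma=\sum_{v\mid q}\int U_{v^2}\,\mathrm{d}\sigma,\qquad U_{v^2}=\prod_{p\mid v}(\tau_p^2-1).
\]
An upper bound for the number of close pairs of lattice points, in the spirit of Linnik's basic lemma, evaluates the term of index $v$ with an error $O(v/q)$. The term $v=1$ gives the Poisson value $1$, and only the term $v=q$ remains. Its error is as large as the main term.

To handle it we factor $q=q_1q_2$ into two parts of similar size. By the same upper bound, the low moments of the two measures $U_{q_1^2}^2\sigma$ and $U_{q_2^2}^2\sigma$ are close to those of explicit product measures. For $p\mid q_1$, the function $\tau_p^2-1$ has mean $1$ for the first and mean $0$ for the second. Its average over many such $p$ therefore concentrates near $1$ for one measure and near $0$ for the other. Thus the two measures are nearly singular, and $\int U_{q_1^2}U_{q_2^2}\,\mathrm{d}\sigma$ is small. The moments required lie slightly outside the available range. We make room for them by discarding a small proportion of the primes, at a cost controlled by Deligne's bound.

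Averages of Hecke translates which nearly fix one vector and nearly annihilate another are a known device in sparse equidistribution; see Venkatesh \cite{Ven} and, for an average over many primes, Einsiedler, Luethi and Shah \cite{ELS}. That absolute values of Hecke eigenvalues gain a constant factor at each prime goes back to Elliott, Moreno and Shahidi \cite{EMS}, and related gains are used by Holowinsky \cite{Hol} and by Blomer and Brumley \cite{BB}. Poisson statistics as the number of prime factors grows occur for the squares modulo $q$ in the work of Kurlberg and Rudnick \cite{KR}, where they come from the Chinese Remainder Theorem.

\subsection*{Structure of the article}
Section~\ref{sec:hecke} expresses the counting function of $\Ecal$ as a polynomial in Hecke operators applied to that of $\Ecal(d)$. In Section~\ref{sec:pairs} we bound the number of close pairs. In Section~\ref{sec:spectral} we compute the low moments of the spectral measure and then bound the moments just beyond their range, which is the main step. Section~\ref{sec:proofs} contains the proofs of Theorems~\ref{thm:var} and~\ref{thm:pair}.

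\section{Hecke operators and lattice points}\label{sec:hecke}
\subsection{Notation}
Fix an admissible $n=dq^2$ with $d$ squarefree. Then $q$ is odd and $d$ is admissible. Let $S$ be the set of prime divisors of $q$, so that $|S|=\omega$, and let $\NS$ be the set of positive integers composed of primes in $S$. We always assume that $\omega$ exceeds a suitable absolute constant. Note that $n\ge q^2\ge(\omega!)^2\ge\omega^\omega$.

We write $A\lesssim B$ if $|A|\le\exp(C\omega^{5/6})B$ for an absolute constant $C$. Since $\sum_{p\in S}p^{-1/6}\ll\omega^{5/6}$, we have
\begin{equation}\label{eq:harmless}
\prod_{p\in S}\big(1+O(p^{-1/6})\big)\lesssim1\qquad\text{and}\qquad\sum_{v\in\NS}v^{-1/6}\lesssim1.
\end{equation}
Put $N_m=|\Ecal(m)|$. Let $\chi$ be the quadratic character of $\Q(\sqrt{-d})$ and let $\rho(m)=\sum_{v\mid m}\chi(v)$.

\begin{lem}\label{lem:euler}
We have $N_d\asymp\sqrt d\prod_{p\le n}(1+\chi(p)/p)$. In particular
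\[
(\log n)^{-1}\ll N_d/\sqrt d\ll\log n.
\]
\end{lem}
\begin{proof}
The formulas of Gauss and Dirichlet give $N_d\asymp\sqrt d\,L(1,\chi)$. By \cite{OpenAI} or \cite[Theorem~1]{Kerr}, there is an absolute $c'>0$ such that every zero $\beta\in(0,1)$ of the $L$-function of a primitive real character of conductor $f\ge3$ satisfies $(1-\beta)\log f\ge c'$. With \cite[Theorem~11.4]{MV} this gives $L'/L(s,\chi)\ll\log n$ for $1\le s\le2$. Hence $L(1,\chi)\asymp L(1+1/\log n,\chi)$, and by Mertens' estimates the latter is comparable to the product.
\end{proof}

\subsection{The Eichler relation}
Fix a real-valued $\phi\in L^2(\Sph)$ with $\|\phi\|_2=1$, and define $Z_m\in L^2(G)$ by
\[
Z_m(g)=\sum_{x\in\Ecal(m)}\phi(g^{-1}\hat x).
\]
We put $Z_m=0$ if $m$ is not an integer, and we define $Z_\Ecal$ by the same sum over $\Ecal$.

Identify $\Z^3$ with the pure quaternions in the Hurwitz order $\Ocal$, and let $R_\alpha\in G$ denote conjugation by a non-zero $\alpha\in\Ocal$. For an odd prime $p$ there are $24(p+1)$ elements of norm $p$, and we set
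\[
T_pF(g)=\frac1{24}\sum_{\alpha\in\Ocal,\ \alpha\bar\alpha=p}F(R_\alpha g)\qquad(F\in L^2(G)).
\]
These operators are self-adjoint, they commute, and they act on constants by $p+1$. On the space $L_0^2(G)$ of functions of mean zero they satisfy the Ramanujan bound
\begin{equation}\label{eq:deligne}
\|T_p\|_{L_0^2(G)}\le2\sqrt p.
\end{equation}
Indeed, $L_0^2(G)$ is a sum of copies of the spaces of spherical harmonics of positive degree. On these, the non-zero eigenvalues of $T_p/\sqrt p$ are normalized Hecke eigenvalues of holomorphic cusp forms, to which Deligne's theorem \cite{Deligne} applies (cf.~\cite{LPS}).

The next relation is classical and goes back to Eichler.
\begin{lem}\label{lem:eichler}
For every odd prime $p$ and every $m\ge1$,
\[
T_pZ_m=Z_{p^2m}+\Big(\frac{-m}{p}\Big)Z_m+pZ_{m/p^2}.
\]
\end{lem}
\begin{proof}
Let $\alpha$ run over the elements of norm $p$ modulo left multiplication by units. The $p+1$ orders $\alpha^{-1}\Ocal\alpha$ lie in $p^{-1}\Ocal$ and agree with $\Ocal$ away from $p$. Under $\Ocal\otimes\Z_p\cong M_2(\Z_p)$ they become the endomorphism rings of the $p+1$ sublattices of index $p$ in $\Z_p^2$. Thus $T_pZ_m(g)$ is the sum of $\phi(g^{-1}\hat y)$ over $y\in\Ecal(p^2m)$, where $y$ is counted once for each sublattice preserved by $y/p$.

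If $p\nmid y$, then $y^2=-p^2m$ shows that $y\Z_p^2+p\Z_p^2$ is such a sublattice. It is the only one, since every sublattice preserved by $y/p$ contains $y\Z_p^2$. If $y=px$ with $p\nmid x$, the sublattices correspond to the $1+(\frac{-m}p)$ eigenlines of $x$ modulo $p$. If $p^2\mid y$, then $p\mid m$ and all $p+1$ sublattices are preserved.
\end{proof}

\subsection{Polynomials in the Hecke operators}
Define polynomials $u_j$ by $u_{-1}=0$, $u_0=1$ and $u_{j+1}(t)=tu_j(t)-u_{j-1}(t)$. For $j\ge0$ they are orthonormal for the Sato--Tate measure on $[-2,2]$, they are bounded there by $j+1$, and
\begin{equation}\label{eq:product}
u_iu_j=\sum_{h=0}^{\min(i,j)}u_{i+j-2h}.
\end{equation}
Let $\nu$ be the product of the Sato--Tate measures on $[-2,2]^S$, with coordinates $\tau=(\tau_p)_{p\in S}$. For $\ell\in\NS$ we put $U_\ell(\tau)=\prod_{p^j\|\ell}u_j(\tau_p)$, and we define $P_\ell$ multiplicatively by
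\[
P_{p^j}=p^{j/2}U_{p^j}-\chi(p)p^{(j-1)/2}U_{p^{j-1}}\qquad(j\ge1).
\]
These definitions give
\begin{gather}
\sqrt\ell\,U_\ell=\sum_{v\mid\ell}\chi(\ell/v)P_v,\label{eq:inversion}\\
\sqrt p\,\tau_p=P_p+\chi(p),\qquad\sqrt p\,\tau_pP_{p^j}=P_{p^{j+1}}+pP_{p^{j-1}}\quad(j\ge1).\label{eq:recursion}
\end{gather}
Write $\bT=(T_p/\sqrt p)_{p\in S}$. Comparing \eqref{eq:recursion} with Lemma~\ref{lem:eichler}, one prime at a time, we find
\begin{equation}\label{eq:lift}
Z_{d\ell^2}=P_\ell(\bT)Z_d\qquad(\ell\in\NS).
\end{equation}
Hence $Z_\Ecal=W(\bT)Z_d$, where $W=P_q$ if $\Ecal=\Ecal(n)$, and by inclusion and exclusion $W=\prod_{p^k\|q}(P_{p^k}-P_{p^{k-1}})$ if $\Ecal=\Ecal^*(n)$. In both cases \eqref{eq:product} yields an expansion
\begin{equation}\label{eq:expansion}
W^2=q\sum_{\ell\mid q^2}c_\ell U_\ell,\qquad|c_\ell|\le\prod_{p\in S}(1+p^{-1/2})^4\lesssim1.
\end{equation}

Let $\tau^\circ_p=(p+1)/\sqrt p$. Then $P_{p^j}(\tau^\circ)=p^j+(1-\chi(p))(p^{j-1}+\dots+1)$. Taking $\phi=1$ in \eqref{eq:lift}, we obtain
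\begin{equation}\label{eq:counts}
N_{d\ell^2}\lesssim\ell N_d,\qquad N=W(\tau^\circ)N_d\ge qN_d\prod_{p\in S}\Big(1-\frac1p\Big)\ge\frac{qN_d}{\omega}.
\end{equation}

The Poisson main term will come from the linear functional $\mu$ on polynomials in $\tau$ defined by $\mu(P_\ell)=1$ for all $\ell\in\NS$. By \eqref{eq:inversion} we have $\mu(U_\ell)=\rho(\ell)/\sqrt\ell$.
\begin{lem}\label{lem:model}
We have $\mu(W^2)=N/N_d$. Moreover $\mu(Q)\lesssim\int|Q|\,\mathrm{d}\nu$ for every polynomial $Q$.
\end{lem}
\begin{proof}
For $i\le k$, the recursion \eqref{eq:recursion} writes $(\sqrt p\,\tau_p)^iP_{p^k}$ as a combination of the $P_{p^j}$ whose coefficients sum to $(p+1)^i$. Hence $\mu(P_{p^j}P_{p^k})=P_{p^j}(\tau^\circ)$ for $j\le k$, and consequently
\[
\mu\big((P_{p^k}-P_{p^{k-1}})^2\big)=P_{p^k}(\tau^\circ)-P_{p^{k-1}}(\tau^\circ).
\]
As $\mu$ factors over the primes, $\mu(W^2)=W(\tau^\circ)$ for both choices of $W$.

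The functional $\mu$ is integration against $\nu$ with the density
\[
\prod_{p\in S}\sum_{j\ge0}\rho(p^j)p^{-j/2}u_j(\tau_p)=\prod_{p\in S}\big(1+O(p^{-1/2})\big),
\]
and the second claim follows from \eqref{eq:harmless}.
\end{proof}

\section{An upper bound for the number of close pairs}\label{sec:pairs}
Let $\eta\in(0,\frac1{50}]$ be an absolute constant, to be chosen in Section~\ref{sec:proofs}. No constant in this section or the next depends on it. We set
\[
\lambda=\omega^{\eta\omega},\qquad a=\frac{\lambda}{qN_d},\qquad D=\frac{q^2}{\lambda^2},
\]
and note that $\lambda\le q^{1/25}\le n^{1/50}$. The aim of this section is the following
\begin{prop}\label{prop:pairs}
Let $\ell\in\NS$ with $\ell\le D$. The number of pairs $(x,y)\in\Ecal(d)\times\Ecal(d\ell^2)$ with $0<|\hat x-\hat y|^2\le16a$ is
\[
\lesssim N_d\sqrt\ell\,(\ell/D)^{1/3}.
\]
\end{prop}
We follow the method of \cite{BRS}, where pairs on a single sphere are counted by a local formula and an upper bound sieve. Since $\omega$ may be very small compared with $n$, we cannot afford to lose even a factor $\log\log n$, and so we give the details.

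\subsection{Pairs with a given inner product}
Put $M=2d\ell$ and $\Delta(t)=t(M-t)$. For a prime $p$ and $k=v_p(\Delta(t))<\infty$ we define $f_p(t)$ as follows.
\begin{itemize}
\item If $p=2$, then $f_p(t)=k+1$.
\item If $p\nmid2d$, then $f_p(t)=\rho(p^k)$.
\item If $p\mid d$ is odd and $p\nmid t$, then $k=0$ and $f_p(t)=1$.
\item If $p\mid d$ is odd and $p\mid t$, then $k\ge2$. We put $f_p(t)=0$ if $-\Delta(t)/p^2$ is a quadratic non-residue modulo $p$, and $f_p(t)=2$ otherwise.
\end{itemize}
The next lemma is an upper bound version of the formula of Venkov and Pall (cf.~\cite{BRS,EMV}).

\begin{lem}\label{lem:local}
For $0<t<M$, the number of pairs $(x,y)\in\Ecal(d)\times\Ecal(d\ell^2)$ with $x\cdot y=d\ell-t$ is $O\big(\prod_pf_p(t)\big)$.
\end{lem}
\begin{proof}
Write $b=d\ell-t$ and $\Delta=\Delta(t)$, and let $(x,y)$ be such a pair. As $x$ is primitive, the binary lattice $\Lambda_x=x^\perp\cap\Z^3$ has determinant $d$. It contains $x\times y$, and
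\[
|x\times y|^2=d^2\ell^2-b^2=\Delta,\qquad dy=bx+(x\times y)\times x.
\]
Let $x_0=(0,0,\sqrt d)$, and place in $x_0^\perp$ one representative of each proper isometry class of the oriented lattices $\Lambda_x$. There is a rotation $g$ taking $x$ to $x_0$ and $\Lambda_x$ to its representative $\Lambda$. Then $z=g(x\times y)$ lies in $\Lambda$, and $\Lambda'=g\Z^3$ is an integral lattice which contains $\Lambda\oplus\Z x_0$ with index $d$ and contains
\[
y_0=gy=(bx_0+z\times x_0)/d.
\]
The triple $(\Lambda,z,\Lambda')$ determines $(x,y)$ up to the $24$ elements of $\SO(\Z)$, so it suffices to count triples.

If $d\equiv1,2\bmod4$, the quadratic form on $\Lambda$ has the fundamental discriminant $-4d$. If $d\equiv3\bmod8$, all coordinates of $x$ are odd, so the form takes even values and is twice a form of fundamental discriminant $-d$. By Dirichlet's formula there are at most $6\rho(\Delta)$ pairs $(\Lambda,z)$ in the first case, and at most $6\rho(\Delta/2)$ in the second (none if $\Delta$ is odd). As $\rho(p^k)=1$ for $p\mid d$, both numbers are at most $6f_2(t)\prod_{p\nmid2d}f_p(t)$.

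Now fix $(\Lambda,z)$. For $p\mid d$, the $p$-part of the discriminant group of $\Lambda\oplus\Z x_0$ is a plane over $\F_p$ with a non-degenerate symmetric pairing. The lattice $\Lambda'$ is determined by an isotropic line in each of these planes. There are at most three choices for $p=2$ and at most two for odd $p$. If $p\nmid b$, then $y_0$ has a non-zero component in the plane, which determines the line. So there are at most $3\cdot2^h$ lattices $\Lambda'$, where $h$ is the number of odd primes dividing both $d$ and $t$.

It remains to show that there is no pair if $f_p(t)=0$ for one of these $h$ primes. Modulo such a prime, $x$ is a non-zero isotropic vector in $\F_p^3$. This space has determinant $1$, so it is the sum of a hyperbolic plane and a line with the form $-u^2$. The latter is the form induced on $x^\perp/\F_px$. The vector $y$ is isotropic and lies in $x^\perp$ modulo $p$, so it is congruent to a multiple of $x$. Hence $(x\times y)/p$ is an integer vector orthogonal to $x$, and its norm $\Delta/p^2$ is congruent to $-u^2$ for some $u$. Thus $f_p(t)=2$.
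\end{proof}

\subsection{A sieve bound}
On the set of $t\in\Z_p$ with $v_p(\Delta(t))=k$, the function $f_p$ depends only on $t$ modulo $p^{k+1}$ and satisfies $0\le f_p\le k+1$. It equals $1$ if $k=0$. Let $\bar f_p$ be its mean over $\Z_p$, and let $\mathfrak S=\prod_{p\le n}\bar f_p$. The next lemma uses only these properties, and its proof is the argument of Shiu \cite{Shiu} and Nair \cite{Nair}.

\begin{lem}\label{lem:sieve}
If $n^{1/10}\le H<M\le2n$, then $\sum_{1\le t\le H}\prod_pf_p(t)\ll H\mathfrak S$.
\end{lem}
\begin{proof}
Let $X=H^{1/10}$, so that $X<\Delta(t)\le n^2\le X^{200}$. Let $g_p\le\min(2/p,2/3)$ be the proportion of $t$ with $p\mid\Delta(t)$; here we use that $M$ is even. Since $\bar f_p\ge1-g_p$, we have
\begin{equation}\label{eq:partial}
\prod_{p<y}\bar f_p\ll\mathfrak S\Big(\frac{\log n}{\log y}\Big)^2\qquad(2\le y\le n).
\end{equation}
In particular $\mathfrak S\gg(\log n)^{-2}$. By the divisor bound, any set of $O(HX^{-1/9})$ values of $t$ may therefore be ignored.

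Define a multiplicative function $\gamma$ by
\[
(1-g_p)\gamma(p^k)=\int_{v_p(\Delta(t))=k}f_p(t)\,\mathrm{d}t,
\]
so that $(1-g_p)\sum_{k\ge0}\gamma(p^k)=\bar f_p$. If $p^k\mid\Delta(t)$, then $p^{\lceil k/2\rceil}$ divides $t$ or $M-t$. Hence $\gamma(p^k)\ll(k+1)p^{-\lceil k/2\rceil}$.

For $w,y\le X$, let $\Sigma(w,y)$ be the sum of $\prod_{p\mid w}f_p(t)$ over those $t\le H$ for which $\Delta(t)/w$ is an integer coprime to $w$ and free of primes less than $y$. We split $t$ into residue classes modulo $w\prod_{p\mid w}p\le X^2$. In each class we apply the upper bound sieve \cite[Theorem~2.2]{HalRic} with the primes $p<y$ not dividing $w$. This gives
\begin{equation}\label{eq:brun}
\Sigma(w,y)\ll H\gamma(w)\prod_{p<y}(1-g_p).
\end{equation}

Order the prime powers exactly dividing $\Delta(t)$ by the size of the prime. Let $w$ be the longest initial product not exceeding $X$, and let $p_0^k$ be the next prime power. Then $wp_0^k>X$, and
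\[
\prod_{p\ge p_0}f_p(t)\le2^{200\log X/\log p_0}.
\]
We distinguish four cases.

Suppose first that $p_0\ge X^{1/4}$. These $t$ contribute $\ll\sum_{w\le X}\Sigma(w,X^{1/4})$, which is $O(H\mathfrak S)$ by \eqref{eq:brun} and \eqref{eq:partial}.

Suppose that $p_0<X^{1/4}$ and $w\le X^{1/4}$. Then $p_0^k>X^{3/4}$, so $t$ or $M-t$ is divisible by a power $p_0^j\in(X^{1/4},X^{1/2}]$ with $j\ge2$. There are $O(HX^{-1/8})$ such $t$.

Suppose that $w>X^{1/4}$ and $p_0\le\log X$. There are $X^{o(1)}$ integers $w\le X$ composed of primes up to $\log X$, and each divides $\Delta(t)$ for at most $Hw^{-1/2}X^{o(1)}$ values of $t$. So this case may be ignored as well.

In the remaining case $w>X^{1/4}$ and $\log X<p_0<X^{1/4}$. Let $r\ge4$ be the integer with $X^{1/(r+1)}\le p_0<X^{1/r}$, and put $y=X^{1/r}$ and $\theta=1000/\log y$. As $y>\log X$ and $n$ is large, $\theta\le\frac1{10}$. Thus
\[
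\sum_{p<y}\sum_{k\ge1}\gamma(p^k)(p^{k\theta}-1)\ll\theta\sum_{p<y}\frac{\log p}{p}\ll1.
\]
We insert the factor $(w/X^{1/4})^\theta\ge1$ and use $X^{-\theta/4}=e^{-250r}$. The sum of $\gamma(w)$ over $w>X^{1/4}$ composed of primes less than $y$ is then
\[
\ll e^{-250r}\prod_{p<y}\sum_{k\ge0}\gamma(p^k).
\]
Since $p_0\ge\sqrt y$, we may apply \eqref{eq:brun} to $\Sigma(w,\sqrt y)$. By \eqref{eq:partial}, this value of $r$ contributes $\ll2^{200r}e^{-250r}r^2H\mathfrak S$, and the sum over $r$ converges.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pairs}]
We first estimate $\mathfrak S$. For every prime, $\bar f_p=1+O(1/p)$. If $p\nmid2d\ell$, then $\Delta$ has two simple roots modulo $p$, so $\bar f_p=1+2\chi(p)/p+O(p^{-2})$. Suppose that $p\mid d$ and $p\nmid2\ell$. For $t=pt'$ we have $-\Delta(t)/p^2=t'(t'-M/p)$ with $p\nmid M/p$. This is a non-residue for exactly $(p-1)/2$ classes $t'$, and so $\bar f_p=1+p^{-2}$. Lemma~\ref{lem:euler} and \eqref{eq:harmless} now give $\mathfrak S\lesssim N_d^2/d$.

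If $x\cdot y=d\ell-t$, then $|\hat x-\hat y|^2=2t/(d\ell)$. So we are counting pairs with $1\le t\le H=8d\ell a$. Note that $H<M\le2n$ and
\[
HN_d^2/d=8N_d\ell\lambda/q=8N_d\sqrt\ell\,(\ell/D)^{1/2}.
\]
If $H\ge n^{1/10}$, the claim follows from Lemmas~\ref{lem:local} and~\ref{lem:sieve}.

If $H<n^{1/10}$, then Lemmas~\ref{lem:local} and~\ref{lem:euler} and the divisor bound show that there are $O(n^{1/18}HN_d^2/d)$ pairs. In this case
\[
\frac\ell D=\frac{\lambda HN_d}{8dq}\ll n^{\frac1{50}+\frac1{10}-\frac12}\log n\ll n^{-1/3}.
\]
Hence $n^{1/18}\ll(D/\ell)^{1/6}$, and the claim follows again.
\end{proof}

\section{Moments of the spectral measure}\label{sec:spectral}
From now on we assume that $\phi$ is supported in a cap of area $a$. Let $Z_m^0$ be the projection of $Z_m$ to $L_0^2(G)$. By \eqref{eq:deligne} and the spectral theorem, there is a finite positive measure $\sigma$ on $[-2,2]^S$ such that for every polynomial $Q$
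\[
\sigma(Q)=\int Q\,\mathrm{d}\sigma=\frac1{N_d}\langle Q(\bT)Z_d^0,Z_d^0\rangle.
\]

\subsection{Moments of level at most $D$}
\begin{prop}\label{prop:low}
If $\ell\in\NS$ and $\ell\le D$, then $\sigma(U_\ell)-\mu(U_\ell)\lesssim(\ell/D)^{1/3}$.
\end{prop}
\begin{proof}
For $\xi,\zeta\in\Sph$ let $\kappa(\xi,\zeta)=\int_G\phi(g^{-1}\xi)\phi(g^{-1}\zeta)\,\mathrm{d}g$. Then $\kappa(\xi,\xi)=1$ and $|\kappa|\le1$. A cap of area $a$ has Euclidean radius $2\sqrt a$, so $\kappa(\xi,\zeta)=0$ if $|\xi-\zeta|^2>16a$. By \eqref{eq:lift},
\[
N_d\,\sigma(P_\ell)=\sum_{x\in\Ecal(d)}\sum_{y\in\Ecal(d\ell^2)}\kappa(\hat x,\hat y)-N_dN_{d\ell^2}\Big(\int_{\Sph}\phi\Big)^2.
\]
The pairs with $y=\ell x$ contribute $N_d$, and the other pairs are bounded by Proposition~\ref{prop:pairs}. Since $(\int\phi)^2\le a$, the last term is $\lesssim N_d^2\ell a=N_d\sqrt\ell(\ell/D)^{1/2}$ by \eqref{eq:counts}. Therefore
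\[
\sigma(P_\ell)-\mu(P_\ell)\lesssim\sqrt\ell\,(\ell/D)^{1/3}.
\]
We apply this to each divisor of $\ell$ in \eqref{eq:inversion} and use $\sum_{v\mid\ell}(v/\ell)^{5/6}\lesssim1$.
\end{proof}

For a polynomial $Q=\sum b_\ell U_\ell$, we call the largest $\ell$ with $b_\ell\ne0$ the \emph{level} of $Q$, and we put $\|Q\|=\sum|b_\ell|\ell^{1/3}$. Proposition~\ref{prop:low} and Lemma~\ref{lem:model} imply the following
\begin{cor}\label{cor:low}
If $Q$ has level at most $D$, then $\sigma(Q)\lesssim\int|Q|\,\mathrm{d}\nu+D^{-1/3}\|Q\|$.
\end{cor}

\subsection{Moments of level near $D$}
Proposition~\ref{prop:low} gives no saving when $\ell$ is close to $D$. We now obtain one from the positivity of $\sigma$, even for $\ell$ somewhat larger than $D$.

\begin{prop}\label{prop:high}
There is an absolute constant $c_0>0$ with the following property. If $\ell\in\NS$ has at least $\frac34\omega$ distinct prime factors and $\ell\le D\omega^{c_0\omega}$, then
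\[
\int|U_\ell|\,\mathrm{d}\sigma\le e^{-c_0\omega}.
\]
\end{prop}
\begin{proof}
Let $\delta=10^{-9}$, $c_0=\delta/2$ and $m=\lfloor\delta\omega\rfloor$. Call the $\lfloor\omega/2\rfloor$ least prime divisors of $\ell$ \emph{small}, and let $R$ be the largest of them. As these primes are odd, $R\ge\omega$, and so $\omega^{c_0\omega}\le R^m$.

\emph{Lowering the level.} At least $\omega/4\ge6m$ prime divisors of $\ell$ exceed $R$. At $6m$ of them we apply the inequality $|u_j|\le2|u_{j-1}|+|u_{j-2}|$, which holds on $[-2,2]$ for $j\ge1$. This gives
\[
\int|U_\ell|\,\mathrm{d}\sigma\le3^{6m}\int|U_{\ell'}|\,\mathrm{d}\sigma
\]
for some divisor $\ell'$ of $\ell$ which is divisible by all small primes and satisfies
\[
\ell'\le\ell R^{-6m}\le DR^{-5m}.
\]

\emph{Splitting into two halves.} List the prime factors of $\ell'$ with multiplicity in increasing order. Let $\ell_-$ be the longest initial product not exceeding $\sqrt{\ell'}$, let $p_*$ be the next prime, and write $\ell'=\ell_-p_*\ell_+$. Then $\ell_+<\sqrt{\ell'}$, and no prime other than $p_*$ divides both $\ell_-$ and $\ell_+$. The identity
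\[
u_{i+j+1}=u_1u_iu_j-u_{i-1}u_j-u_iu_{j-1}\qquad(i,j\ge0),
\]
which follows from \eqref{eq:product}, yields
\[
U_{\ell'}=\tau_{p_*}U_{\ell_-}U_{\ell_+}-U_{\ell_-/p_*}U_{\ell_+}-U_{\ell_-}U_{\ell_+/p_*},
\]
where terms with a non-integral index are omitted. Hence
\begin{equation}\label{eq:split}
\int|U_\ell|\,\mathrm{d}\sigma\le4\cdot3^{6m}\int|U_{\ell_1}U_{\ell_2}|\,\mathrm{d}\sigma
\end{equation}
for some $\ell_1,\ell_2\in\NS$ with $\ell_1^2,\ell_2^2\le DR^{-5m}$, such that every small prime other than $p_*$ divides exactly one of them. After exchanging $\ell_1$ and $\ell_2$ if necessary, there is a set $S_0$ of $s\ge\omega/5$ small primes which divide $\ell_1$ and do not divide $\ell_2$.

\emph{Separating the halves.} Consider the average
\[
Y=\frac1s\sum_{p\in S_0}u_2(\tau_p).
\]
Both $U_{\ell_1}^2\nu$ and $U_{\ell_2}^2\nu$ are product probability measures. So for each of them the variables $u_2(\tau_p)\in[-1,3]$, $p\in S_0$, are independent. By \eqref{eq:product}, the coefficient of $u_2$ in $u_j^2$ is $1$ for $j\ge1$ and $0$ for $j=0$. These variables therefore have mean $1$ for the first measure and mean $0$ for the second. By Hoeffding's inequality, $Y$ deviates from its mean by more than $t$ with probability at most $2e^{-st^2/8}$. Its central moment of order $2m$ is thus at most $2\,m!\,(8/s)^m\le2(40\delta)^m$. In other words, the non-negative polynomials
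\[
Q_1=U_{\ell_1}^2(1-Y)^{2m},\qquad Q_2=U_{\ell_2}^2Y^{2m}
\]
satisfy $\int Q_i\,\mathrm{d}\nu\le2(40\delta)^m$.

We transfer this bound to $\sigma$. The polynomial $U_{\ell_i}^2=\sum_{v\mid\ell_i}U_{v^2}$ has level $\ell_i^2$ and norm $\|U_{\ell_i}^2\|\lesssim\ell_i^{2/3}$. By \eqref{eq:product}, multiplication by $Y$ or by $1-Y$ increases the level by a factor at most $R^2$ and the norm by a factor at most $4R^{2/3}$. So $Q_i$ has level at most $\ell_i^2R^{4m}\le DR^{-m}$, and
\[
D^{-1/3}\|Q_i\|\lesssim(16R^{-1/3})^m\le(40\delta)^m,
\]
because $R\ge\omega$ is large. Corollary~\ref{cor:low} now gives
\[
\sigma(U_{\ell_i}^2)\lesssim1,\qquad\sigma(Q_i)\lesssim(40\delta)^m\qquad(i=1,2).
\]

At every point, $|Y|\ge\frac12$ or $|1-Y|\ge\frac12$. Hence, by the Cauchy--Schwarz inequality,
\begin{align*}
\int|U_{\ell_1}U_{\ell_2}|\,\mathrm{d}\sigma&\le2^m\int|U_{\ell_1}U_{\ell_2}|\big(|Y|^m+|1-Y|^m\big)\,\mathrm{d}\sigma\\
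&\le2^m\Big(\sigma(U_{\ell_1}^2)^{1/2}\sigma(Q_2)^{1/2}+\sigma(Q_1)^{1/2}\sigma(U_{\ell_2}^2)^{1/2}\Big)\\
&\lesssim\big(2\sqrt{40\delta}\big)^m.
\end{align*}
Since $3^6\cdot2\sqrt{40\delta}<0.3<e^{-1}$, it follows from \eqref{eq:split} that $\int|U_\ell|\,\mathrm{d}\sigma\lesssim e^{-m}$. For large $\omega$ this proves the proposition.
\end{proof}

\section{The number variance and the pair correlation}\label{sec:proofs}
\subsection{The number variance}
We choose $\eta$ so that only few moments require Proposition~\ref{prop:high}.
\begin{lem}\label{lem:few}
There is an absolute constant $0<\eta\le\min(\frac1{50},\frac{c_0}2)$ for which the number of $v\in\NS$ with $v\le\lambda^6$ is $\lesssim e^{c_0\omega/2}$. Each such $v$ has at most $\omega/4$ distinct prime factors.
\end{lem}
\begin{proof}
Fix $B$ with $(1-e^{-B/2})^{-1}\le e^{c_0/4}$, take $\eta$ so small that also $6\eta B\le c_0/4$, and let $\theta=B/\log\omega$. The number in question is at most
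\[
\sum_{v\in\NS}(\lambda^6/v)^\theta=e^{6\eta B\omega}\prod_{p\in S}(1-p^{-\theta})^{-1}.
\]
Each prime $p\le\sqrt\omega$ gives a factor $O(\log\omega)$, and the product of these factors is $\lesssim1$. Each larger prime gives a factor at most $e^{c_0/4}$. This proves the first claim. The second follows from $\lceil\omega/4\rceil!>\omega^{\omega/5}>\lambda^6$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:var}]
Take $c=\eta/2$ and normalize $\|\phi\|_2=1$. By \eqref{eq:counts} we have $\omega^{c\omega}/N\le a$, so Section~\ref{sec:spectral} applies to $\phi$. Since $Z_\Ecal=W(\bT)Z_d$, the variance equals $N_d\,\sigma(W^2)$. Put $E(\ell)=\sigma(U_\ell)-\mu(U_\ell)$. Lemma~\ref{lem:model}, \eqref{eq:expansion} and \eqref{eq:counts} give
\[
\Var(\Ecal,\phi)-N=qN_d\sum_{\ell\mid q^2}c_\ell E(\ell)\lesssim N\sum_{v\mid q^2}|E(q^2/v)|.
\]
For $\ell=q^2/v$ we have $\ell/D=\lambda^2/v$. By Proposition~\ref{prop:low} and \eqref{eq:harmless}, the terms with $v>\lambda^6$ sum to
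\[
\lesssim\sum_{\substack{v\in\NS\\v>\lambda^6}}\Big(\frac{\lambda^2}{v}\Big)^{1/3}\le\lambda^{-1/3}\sum_{v\in\NS}v^{-1/6}\lesssim\omega^{-\eta\omega/3}.
\]

Now let $v\le\lambda^6$. By Lemma~\ref{lem:few}, $\ell=q^2/v$ has at least $\frac34\omega$ distinct prime factors, and $\ell\le D\lambda^2\le D\omega^{c_0\omega}$. So Proposition~\ref{prop:high} gives $|\sigma(U_\ell)|\le e^{-c_0\omega}$. Moreover $\mu(U_\ell)=\rho(\ell)/\sqrt\ell\ll\ell^{-1/4}\le e^{-c_0\omega}$. By Lemma~\ref{lem:few}, these terms sum to $\lesssim e^{-c_0\omega/2}$.

Altogether $\Var(\Ecal,\phi)-N\lesssim Ne^{-c_0\omega/2}$. As $c\le c_0/4$, the theorem follows.
\end{proof}

\subsection{The pair correlation}
\begin{proof}[Proof of Theorem~\ref{thm:pair}]
Let $c$ be the constant of Theorem~\ref{thm:var} and put $\varepsilon=e^{-c\omega}$. We prove Theorem~\ref{thm:pair} with $c/9$ in place of $c$. Let $B(\xi,\vartheta)$ be the open cap of angular radius $\vartheta$ about $\xi$, and let $A(\vartheta)=\sin^2(\frac12\min(\vartheta,\pi))$ be its area. Choose $\vartheta\le\pi$ with $A(\vartheta)=r^2/4$, and put $s=NA(\vartheta)$. Our assumption on $r$ gives $s\ge\varepsilon^{1/4}$, and it suffices to show
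\begin{equation}\label{eq:goal}
K_r(\Ecal)=Ns\big(1+O(\varepsilon^{1/4})\big).
\end{equation}
We will use that $A(\vartheta')=A(\vartheta)(1+O(\varepsilon^{1/2}))$ whenever $\vartheta'=\vartheta(1+O(\varepsilon^{1/2}))$.

Suppose first that $s\le\varepsilon^{-2}$, and let $\beta=\varepsilon^{1/2}\vartheta$. A cap of radius $\vartheta+\beta$ has area at most $4s/N\le\omega^{c\omega}/N$. By Theorem~\ref{thm:var} and polarization, the covariance of the counting functions of any $\phi,\psi$ supported in this cap is $N\langle\phi,\psi\rangle+O(\varepsilon N\|\phi\|_2\|\psi\|_2)$. Take for $\phi$ and $\psi$ the indicator functions of concentric caps of radii $\vartheta\pm\beta$ and $\beta$. Then $N\langle\phi,\psi\rangle=NA(\beta)$ is exactly the contribution of the diagonal $x=y$. Dividing by $A(\beta)$, we obtain
\[
\sum_{\substack{x,y\in\Ecal\\x\ne y}}\frac{\vol\big(B(\hat x,\vartheta\pm\beta)\cap B(\hat y,\beta)\big)}{A(\beta)}=N^2A(\vartheta\pm\beta)+O(\varepsilon^{1/2}N).
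\]
The left-hand side is at least $K_r(\Ecal)$ for the upper sign and at most $K_r(\Ecal)$ for the lower sign. This proves \eqref{eq:goal} in this case.

Suppose now that $s>\varepsilon^{-2}$. Choose $\beta$ with $NA(\beta)=\varepsilon^{-1}$, so that $\beta\ll\varepsilon^{1/2}\vartheta$, and let
\[
\Phi(\xi)=A(\beta)^{-1}\big|\{x\in\Ecal:\hat x\in B(\xi,\beta)\}\big|.
\]
This function has mean $N$, and Theorem~\ref{thm:var} gives $\|\Phi-N\|_2^2\ll\varepsilon N^2$. By the Cauchy--Schwarz inequality,
\[
\int_{\Sph}\int_{B(\xi,\vartheta\pm2\beta)}\Phi(\xi)\Phi(\zeta)\,\mathrm{d}\zeta\,\mathrm{d}\xi=N^2A(\vartheta\pm2\beta)\big(1+O(\varepsilon)\big).
\]
By the triangle inequality, the left-hand side is at least $K_r(\Ecal)+N$ for the upper sign and at most $K_r(\Ecal)+N$ for the lower sign. Since $N\le\varepsilon^2Ns$, this proves \eqref{eq:goal}.
\end{proof}

\end{document}
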